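\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks, linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ul}{\mathrm{ul}}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator*{\slim}{s-lim}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{\textbf{Sharp global well-posedness of the defocusing Calogero--Moser derivative nonlinear Schr\"odinger equation with a nonvanishing condition at infinity}}
\author{Claude}
\date{Autonomous unpublished manuscript}

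\begin{document}
\maketitle

\begin{abstract}
We study the defocusing Calogero--Moser derivative nonlinear Schr\"odinger equation
\[
i\partial_t u+\partial_x^2u-2u\,\Pi D(|u|^2)=0
\]
in the spaces $\{u\in L^2_{\loc}(\R): u'\in H^{s-1},\ |u|^2-1\in H^{s-1}\}$. We prove global well-posedness, with bounds uniform in time, for every $s\ge0$. This was known for $s=2$. The new range contains the energy space and the scaling-critical endpoint, and continuity of the flow fails below it. The data have arbitrary size and need not be chiral, and all the solutions are given by an explicit formula. On the zero background, the same proof gives global well-posedness and scattering in the whole of $L^2(\R)$.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the Cauchy problem for the defocusing Calogero--Moser derivative nonlinear Schr\"odinger equation
\begin{equation}\label{eq}
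i\partial_t u+\partial_x^2u-2u\,\Pi D(|u|^2)=0,\qquad (t,x)\in\R\times\R .
\end{equation}
Here $D=-i\partial_x$, and $\Pi$ is the Fourier multiplier with symbol $\mathbf 1_{\xi\ge0}$. Its range in $L^2(\R)$ is the Hardy space $L^2_+$, and solutions without negative frequencies are called chiral. Equation \eqref{eq} is the deep-water case of Pelinovsky's model for internal waves \cite{Pe}. It has dark solitons, whose modulus tends to a positive constant at infinity \cite{Ma}. The scaling $u\mapsto\lambda^{1/2}u(\lambda^2t,\lambda x)$ normalizes this constant to $1$, and shows that $L^2$ is the critical regularity.

For decaying chiral data the theory is complete. G\'erard and Lenzmann \cite{GL} developed the Lax pair formalism for the focusing equation. Killip, Laurens and Vi\c{s}an \cite{KLV} proved that \eqref{eq} is globally well-posed in $L^2_+$, using an explicit formula of the type found by G\'erard \cite{Ge} for the Benjamin--Ono equation. Chen \cite{Ch2} showed that these solutions scatter.

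Less is known without chirality. Local well-posedness in $H^s(\R)$ was proved by de Moura and Pilod \cite{MP} for $s>\frac12$, and by Chapouto, Forlano and Laurens for $s>\frac14$ \cite{CFL1} and then for $s>0$ \cite{CFL2}. For $0<s<\frac12$, the global result of \cite{CFL2} requires small mass. It is conjectured there that, in the defocusing case, the flow preserves $L^2$-equicontinuity for every mass. In $L^2(\R)$, Hadama \cite{Ha} obtained global well-posedness and scattering for small data.

For a nonvanishing condition at infinity, Chen \cite{Ch} proved global well-posedness in
\[
E=\{u\in L^\infty(\R): u',u''\in L^2(\R),\ |u|^2-1\in L^2(\R)\}
\]
and found an explicit formula for the chiral solutions. Akahori, Badreddine, Ibrahim and Kishimoto \cite{ABIK} gave a proof by modified energies, which also covers finite depth and non-integrable variants, at the same regularity. Both results need one derivative more than the energy controls. Explicit formulas for the focusing equation on a nonzero background appear in \cite{Su,SZ}, in the chiral case.

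For $s\ge0$ we set
\[
E^s_1:=\{u\in L^2_{\loc}(\R): u'\in H^{s-1}(\R),\ |u|^2-1\in H^{s-1}(\R)\},
\]
with the distance
\[
d_s(u,v)=\|u-v\|_{L^2_{\ul}}+\|u'-v'\|_{H^{s-1}}+\big\||u|^2-|v|^2\big\|_{H^{s-1}},
\]
where $\|f\|_{L^2_{\ul}}=\sup_x\|f\|_{L^2(x,x+1)}$. Then $E^2_1=E$, with the topology used in \cite{Ch}, and $E^1_1$ is the energy space. Koch and Liao \cite{KL} used this scale, modulo constant phases, for the Gross--Pitaevskii equation. To treat the zero background at the same time, we put $E^s_0:=H^s(\R)$ with its usual norm. Finally, $E^\infty_c:=\bigcap_sE^s_c$.

\subsection{Main results}

\begin{theorem}\label{main}
Let $c\in\{0,1\}$ and $s\ge0$. Every $u_0\in E_c^\infty$ generates a global solution of \eqref{eq}, and the map $(t,u_0)\mapsto u(t)$ has a unique continuous extension
\[
\R\times E^s_c\ni(t,u_0)\longmapsto S(t)u_0\in E^s_c .
\]
It has the following properties.
\begin{enumerate}
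\item[(i)] The maps $S(t)$ form a group. For every $T>0$, the map $u_0\mapsto S(\cdot)u_0$ is continuous from $E^s_c$ to $C([-T,T];E^s_c)$.
\item[(ii)] The orbit $\{S(t)u_0:t\in\R\}$ is bounded in $E^s_c$. The bound is uniform on bounded sets of data if $s>0$, and on compact sets of data if $s=0$.
\item[(iii)] If $s>\frac12$, then $S(t)u_0$ solves \eqref{eq} in the sense of distributions. If $s\ge1$, it is the only solution with datum $u_0$ in $C(I;E^1_c)$, for any interval $I\ni0$.
\end{enumerate}
\end{theorem}

For $s\le\frac12$, solutions are thus understood as the unique limits of smooth solutions, as in \cite{KLV}. We make no claim about the nonlinearity as a distribution in that range. The next result shows that no such extension exists below $s=0$.

\begin{theorem}\label{sharp}
Let $u_0\in E^\infty_c$, let $\psi\in C_c^\infty(\R)$ with $\|\psi\|_{L^2}\le1$, and put $\theta(x)=-\int_x^\infty|\psi|^2$. For every $t>0$,
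\[
S(t)(u_0+e^{-ijx}\psi)\longrightarrow S(t)(e^{i\theta}u_0)\quad\text{in }L^2_{\loc}\text{ as }j\to+\infty .
\]
Hence, if $u_0\neq0$ and $s<0$, the map $C_c^\infty\ni v\mapsto S(t)(u_0+v)$ is discontinuous at $v=0$ from the $H^s$ topology to that of distributions.
\end{theorem}

We now state the explicit formula. Let $X$ be multiplication by $x$, and let $M_t$ be multiplication by $e^{ix^2/4t}$. The Lax operator $L_qf=Df+q\Pi(\bar qf)$ acts on the whole of $L^2(\R)$. In Subsection \ref{s:lax} we show that it is self-adjoint for every $q\in L^2+L^\infty$. For $t\ne0$,
\[
A_t:=2t\,M_t^{-1}L_{M_tu_0}M_t
\]
is a self-adjoint realization of $X+2tL_{u_0}$.

\begin{theorem}\label{formula}
Let $u_0\in E^0_c$ and $t\neq0$. The strong limit
\begin{equation}\label{Uformula}
U(t)=\slim_{\sigma\to+\infty}\ e^{i\sigma X}e^{it\partial_x^2}e^{-i\sigma A_t}
\end{equation}
exists and is unitary on $L^2(\R)$. If $|\Im z|$ is large enough, the equation $(X+2tL_{u_0}-z)p=u_0$ has a unique solution $p\in L^2\cap L^\infty$, and
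\begin{equation}\label{uformula}
S(t)u_0=(X-z)\,U(t)\,p .
\end{equation}
If $c=0$, then $S(t)u_0=U(t)u_0$.
\end{theorem}

\begin{corollary}\label{scat}
There are homeomorphisms $\mathcal N_\pm$ of $L^2(\R)$ such that, for every $u_0\in L^2(\R)$,
\[
\|S(t)u_0-e^{it\partial_x^2}\mathcal N_\pm(u_0)\|_{L^2}\to0\quad\text{as }t\to\pm\infty .
\]
\end{corollary}

The proofs have two main ingredients. The first is the equicontinuity of orbits for large data (Proposition \ref{equi}). It comes from a Riccati equation in the Hardy space, which is coercive for the defocusing sign. For $c=0$ it proves the conjecture of \cite{CFL2} in infinite depth. The second is the identification of the Lax propagator with a wave operator, which depends continuously on rough data (Proposition \ref{weak}).

Several ideas come from earlier work. Combining equicontinuity with an explicit formula is the strategy of \cite{KLV}. The relation $U(t)^*XU(t)=X+2tL_{u_0}$ is the full-line version of the one in \cite{Ge,KLV,Ch}, and goes back to the solution of the Calogero--Moser particle system \cite{OP}. The cutoff $\chi_\eps$ of Subsection \ref{s:cons} is used as in \cite{Ch}. For chiral potentials, the distorted Fourier transform of the Lax operator, which is the stationary form of a wave operator, appears in \cite{FR,Ch2}. The only result on \eqref{eq} that we use without proof is the local existence statement in Theorem \ref{local}.

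\section{Preliminaries}

We fix $c\in\{0,1\}$ and write $E^s=E^s_c$. We denote the $L^p$ norm by $\|\cdot\|_p$, and we set $\langle f,g\rangle=\int f\bar g$, $f_+=\Pi f$, $f_-=f-\Pi f$, and
\[
Y=L^2\cap L^\infty,\qquad Z=L^1+L^2 .
\]
Note that $Z\subset H^{r-1}$ for $r<\frac12$. For $N\ge1$, let $P_N=\varphi(D/N)$, where $\varphi\in C_c^\infty(-2,2)$ is even, takes values in $[0,1]$, and equals $1$ on $[-1,1]$. Inside an operator product, a function stands for the corresponding multiplication operator.

\subsection{The spaces $E^s$ and the Sobolev spaces}

A subset of $E_1^s$ is called bounded if $u'$ and $|u|^2-1$ are bounded in $H^{s-1}$ on it.

\begin{lemma}\label{spaces}
The space $E^s$ is complete, and the following hold.
\begin{enumerate}
\item[(a)] Bounded subsets of $E^0$ are bounded in $L^2_{\ul}$. For fixed $N$ and $k$, the map $u\mapsto(P_Nu,u-P_Nu)$ from $E^0$ to $E^k\times L^2$ is continuous, and bounded on bounded sets.
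\item[(b)] A set is bounded in $E^s$ if and only if it is bounded in $E^0$ and the derivatives are bounded in $H^{s-1}$. The same criterion holds for convergence of sequences.
\item[(c)] If $u\in E^s$, then $P_Nu\to u$ in $E^s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Only $c=1$ needs comment, and completeness is clear. Testing $|u|^2-1$ against translates of a bump function gives the $L^2_{\ul}$ bound. With $\phi=P_Nu$ and $w=u-\phi$, we have
\[
\|\phi\|_{W^{k,\infty}}\lesssim\|u\|_{L^2_{\ul}},\qquad\|\phi'\|_{H^k}\lesssim\|u'\|_{H^{-1}},\qquad\|w\|_{H^s}\lesssim\|u'\|_{H^{s-1}}.
\]
Moreover, $|u|^2-|\phi|^2=2\Re(\bar\phi w)+|w|^2$, and $H^s\cdot H^s\subset H^{s-1}$. Thus $|\phi|^2-1$ is controlled in $H^{-1}$. Its derivative is controlled in every $H^k$, and hence so is $|\phi|^2-1$ itself. The same estimates hold for differences, which gives (a) and (b). For (c), apply the product law to $P_Nu=u+(P_Nu-u)$, where $P_Nu-u\to0$ in $H^s$.
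\end{proof}

We call $\Q\subset E^0$ \emph{equicontinuous} if it is bounded and
\[
\lim_{N\to\infty}\sup_{u\in\Q}\|u-P_Nu\|_2=0 .
\]
Compact subsets of $E^0$ are equicontinuous, as are bounded subsets of $E^s$ for $s>0$. So is the set of all translates of an equicontinuous set. By the Arzel\`a--Ascoli theorem and weak lower semicontinuity, the $L^2_{\loc}$-closure of an equicontinuous set is compact in $L^2_{\loc}$ and is again an equicontinuous subset of $E^0$.

\subsection{The Lax operator with a rough potential}\label{s:lax}

For $q\in L^2+L^\infty$, the operator $T_q=q\Pi\bar q$ maps $Y$ to $Z$. We define
\[
L_q=D+T_q,\qquad\Dom L_q=\{f\in Y: Df+T_qf\in L^2\}.
\]
If $q$ is bounded, then $\Dom L_q=H^1$.

We call $\Q\subset L^2+L^\infty$ \emph{admissible} if, for every $\eps>0$, there is $C_\eps$ such that each $q\in\Q$ can be written $q=\phi+w$ with $\|\phi\|_\infty\le C_\eps$ and $\|w\|_2\le\eps$. Single functions and equicontinuous sets are admissible. Multiplication by unimodular functions preserves admissibility. The next lemma uses Kato's factorization of the resolvent \cite{Ka}.

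\begin{lemma}\label{res}
Let $\Q$ be admissible. There are $\kappa_0\ge1$ and $C$ such that the following hold for $q\in\Q$ and $\kappa:=|\Im z|\ge\kappa_0$.
\begin{enumerate}
\item[(a)] For $h\in Z$, the equation $(D+T_q-z)f=h$ has a unique solution $f=R_q(z)h\in Y$, and $\|f\|_Y\le C\|h\|_Z$. For $g\in L^2$,
\begin{equation}\label{resbd}
\|\bar qR_q(z)g\|_2\le\kappa^{-1/2}\|g\|_2,\qquad\|R_q(z)(qg)\|_2\le\kappa^{-1/2}\|g\|_2 .
\end{equation}
\item[(b)] $L_q$ is self-adjoint, and $\|f\|_Y+\|\bar qf\|_2\le C(\|f\|_2+\|L_qf\|_2)$ on $\Dom L_q$.
\item[(c)] Let $q_j\in\Q$ converge to $q$ in $L^2_{\loc}$. If $f_j\to f$ in $Y$, $g_j\to g$ in $L^2$ and $h_j\to h$ in $Z$, then
\[
\bar q_jf_j\to\bar qf\text{ in }L^2,\qquad q_jg_j\to qg\text{ in }Z,\qquad R_{q_j}(z)h_j\to R_q(z)h\text{ in }Y.
\]
In particular, $e^{i\sigma L_{q_j}}\to e^{i\sigma L_q}$ strongly for every $\sigma\in\R$.
\end{enumerate}
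\end{lemma}

\begin{proof}
The operator $R_0=(D-z)^{-1}$ is convolution with a function of modulus $e^{-\kappa|x|}$ on a half-line. Its norm is at most $\kappa^{-1}$ from $L^2$ to $L^2$, at most $\kappa^{-1/2}$ from $L^1$ to $L^2$ and from $L^2$ to $L^\infty$, and at most $1$ from $L^1$ to $L^\infty$. Write $q=\phi+w$ with $\|w\|_2\le\frac14$, and take $\kappa_0^{1/2}\ge4\|\phi\|_\infty$. Then, on $L^2$,
\[
\|\bar qR_0q\|\le\tfrac14,\qquad\|\bar qR_0\|,\ \|R_0q\|\le\tfrac12\kappa^{-1/2}.
\]
Solving for $\Pi(\bar qf)$ gives
\[
R_q(z)=R_0-R_0q\,(1+\Pi\bar qR_0q)^{-1}\Pi\bar qR_0 ,
\]
which proves (a). This formula also shows that $R_q(z)^*=R_q(\bar z)$ on $L^2$. These operators are injective, and (b) follows.

For (c), write $q_j-q=\phi+w$ with $\|\phi\|_\infty\le2C_\eps$ and $\|w\|_2\le2\eps$. Then
\[
\|(q_j-q)f\|_2\le\|q_j-q\|_{L^2(|x|<R)}\|f\|_\infty+2C_\eps\|f\|_{L^2(|x|>R)}+2\eps\|f\|_\infty ,
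\]
and
\[
\|(q_j-q)g\|_Z\le\|q_j-q\|_{L^2(|x|<R)}\|g\|_2+C\|g\|_{L^2(|x|>R)} .
\]
This gives the first two limits. The third follows from $R_{q_j}-R_q=R_{q_j}(T_q-T_{q_j})R_q$. Finally, strong resolvent convergence implies strong convergence of the unitary groups.
\end{proof}

\subsection{The Lax pair}

From now on, a \emph{solution} is a function $u\in C(I;E^1)$ that satisfies \eqref{eq} in distributions, where $I\ni0$ is an interval. Then $\partial_tu\in C(I;H^{-1})$. For $u\in E^1$ we introduce
\[
\cH_u=D^2+2u\Pi D\bar u,\qquad B_u=u'\Pi\bar u-u\Pi\bar u'+iT_u^2 .
\]
The operator $\cH_u:H^1\to H^{-1}$ is symmetric, and \eqref{eq} reads $i\partial_tu=\cH_uu$. The operator $B_u:H^1\to L^2$ is skew-symmetric, so it extends to a map $L^2\to H^{-1}$. Expanding $L_u^2$ gives $B_u=i(L_u^2-\cH_u)$.

The following identity is known \cite{GL,Ch,CFL1}. We check it at the regularity that we need.

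\begin{lemma}\label{laxeq}
If $u$ is a solution, then $\frac{d}{dt}L_u=[B_u,L_u]$ in $\cL(H^1,H^{-1})$.
\end{lemma}

\begin{proof}
First let $u\in E^\infty$ be a fixed function, and put $K=u\Pi D\bar u$ and $a=\Pi D(|u|^2)$. The Leibniz rule gives
\[
[D^2,T_u]+2[K,D]=(D^2u)\Pi\bar u-u\Pi\overline{(D^2u)} .
\]
We have $D(|u|^2)=a-\bar a$, $\Pi a\Pi=a\Pi$ and $\Pi\bar a\Pi=\Pi\bar a$. Hence
\[
[K,T_u]=u\Pi(a-\bar a)\Pi\bar u=(au)\Pi\bar u-u\Pi\overline{(au)} .
\]
Therefore $[B_u,L_u]=-i[\cH_u,L_u]=v\Pi\bar u+u\Pi\bar v$, where $v=-i\cH_uu$. Both $[B_u,L_u]$ and $v\Pi\bar u+u\Pi\bar v$ are continuous functions of $u\in E^1$ with values in $\cL(H^1,H^{-1})$. So they agree on $E^1$. Along a solution, $v=\partial_tu$.
\end{proof}

\begin{proposition}\label{prop}
Let $u$ be a solution. There is a strongly continuous family of unitary operators $U(t)$ on $L^2$ such that $U(0)=1$ and
\begin{equation}\label{inter}
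L_{u(t)}=U(t)L_{u(0)}U(t)^* .
\end{equation}
For $f\in H^1$, the function $U(t)f$ belongs to $C(I;H^1)\cap C^1(I;H^{-1})$ and solves $i\partial_tg=\cH_ug$. If $g$ is in this class and $i\partial_tg-\cH_ug=r\in C(I;L^2)$, then
\begin{equation}\label{duh}
U(t)^*g(t)=g(0)-i\int_0^tU(\tau)^*r(\tau)\,d\tau .
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $I$ is compact. Write $L=L_{u(t)}$ and $B=B_{u(t)}$. The operators $P_NBP_N$ are bounded and skew-adjoint, so they generate unitary evolutions. Taking a weak limit as $N\to\infty$, we obtain for each $f_0\in L^2$ a weakly continuous solution of $\partial_tf=Bf$ with $f(0)=f_0$ and $\|f(t)\|_2\le\|f_0\|_2$.

The resolvent $R=(L-i)^{-1}$ is continuous in $t$ with values in $\cL(L^2,H^1)$ and in $\cL(H^{-1},L^2)$. By Lemma \ref{laxeq}, $\partial_tR=[B,R]$ in $\cL(L^2)$. Hence, if $f\in L^\infty(I;L^2)$ solves $\partial_tf=Bf$, then $Rf\in L^\infty(I;H^1)$ solves the same equation. By skew-symmetry, $\|Rf\|_2$ is constant.

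It follows that the solution $f(t)=V(t)f_0$ is unique, and that $R(t)V(t)=V(t)R(0)$. It also follows that $V(t)$ is isometric on the range $H^1$ of $R(0)$, hence on $L^2$. Solving backwards shows that $V(t)$ is onto. Being unitary and weakly continuous, $V$ is strongly continuous on $L^2$. By the intertwining relation, it is also strongly continuous on $H^{\pm1}$.

Set $U(t)=V(t)\exp(-itL_{u(0)}^2)$. Then \eqref{inter} holds, and $\partial_tUf=(B-iL^2)Uf=-i\cH_uUf$ for $f\in H^1$. Differentiating $\langle g,Uf\rangle$ gives \eqref{duh}.
\end{proof}

We call $U(t)$ the \emph{propagator} of the solution. By \eqref{duh}, the propagator of $u(t+\cdot)$ at time $-t$ is $U(t)^*$.

\section{Conservation laws and a priori bounds}

\subsection{Conservation laws}\label{s:cons}

For $u\in E^1$ and $\kappa\ge1$, define
\begin{equation}\label{Fdef}
F=F_\kappa[u]:=(L_u-i\kappa)^{-1}\big(Du+u\Pi(|u|^2-c)\big)\in H^1 .
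\end{equation}
This function will play the role of the high-frequency part of $u$.

\begin{lemma}\label{cons}
Let $u$ be a solution with datum $u_0$, and let $\chi_\eps=(1-i\eps x)^{-1}$. For $t\in I$:
\begin{enumerate}
\item[(a)] $\chi_\eps u(t)-U(t)(\chi_\eps u_0)\to0$ in $L^2$ as $\eps\downarrow0$. In particular, $u(t)=U(t)u_0$ if $c=0$.
\item[(b)] $F_\kappa[u(t)]=U(t)F_\kappa[u_0]$.
\item[(c)] $U(t)^*XU(t)=X+2tL_{u_0}$ as self-adjoint operators.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\chi=\chi_\eps$. From $[\Pi D,X]=-i\Pi$ we get $[\Pi D,\chi]=\eps\chi\Pi\chi$ on $H^1$. This identity also holds on constants, since $\chi\in L^2_+$ and $D\chi=\eps\chi^2$. Together with $[D^2,\chi]=2\eps\chi D\chi$, it gives
\begin{equation}\label{comm}
[\cH_u,\chi]=2\eps\,\chi L_u\chi ,
\end{equation}
both on $H^1$ and when applied to $u$. Thus
\[
(i\partial_t-\cH_u)(\chi u)=-2\eps\chi L_u(\chi u)=O(\eps^{1/2})\quad\text{in }L^2,
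\]
locally uniformly in time. Now (a) follows from \eqref{duh}.

Since $\Pi\chi=\chi$, we have
\[
(L_u-c)(\chi u)=D(\chi u)+u\Pi\big((|u|^2-c)\chi\big)\longrightarrow Du+u\Pi(|u|^2-c)\quad\text{in }L^2.
\]
Apply the bounded operator $(L_{u(t)}-c)(L_{u(t)}-i\kappa)^{-1}$ to (a) and use \eqref{inter}. This gives (b).

Finally, $x\chi=i(1-\chi)/\eps$. For a Schwartz function $f$, \eqref{comm} and \eqref{duh} yield
\[
U(t)^*x\chi U(t)f=x\chi f+2\int_0^tU^*\chi L_u\chi Uf\,d\tau\longrightarrow xf+2tL_{u_0}f\quad\text{in }L^2 .
\]
So $xU(t)f\in L^2$, and (c) holds on Schwartz functions. These form a core for $X+2tD=e^{-it\partial_x^2}Xe^{it\partial_x^2}$, and hence for its bounded perturbation $X+2tL_{u_0}$.
\end{proof}

\subsection{Equicontinuity of orbits}

We now show that a small $F$ controls the rest of $u$. For $u\in E^1$, put
\[
n=u-F,\qquad\eta=|n|^2-c,\qquad h=\bar Fn,\qquad g=\bar un-c=\eta+h,\qquad\alpha=\Pi\eta .
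\]
The last four functions lie in $H^1$, and $\eta=\alpha+\bar\alpha$. By \eqref{Fdef},
\begin{equation}\label{neq}
Dn+ug_++i\kappa F=0 .
\end{equation}
Multiply by $\bar n$, use $\bar nu=c+\bar g$, and take imaginary parts. We obtain
\begin{equation}\label{etaeq}
\tfrac12\eta'=\kappa\Re h+\Im\big((c+\overline{g_-})g_+\big).
\end{equation}
Here $g_+=\alpha+h_+$ and $\overline{g_-}=\alpha+\overline{h_-}$ both belong to $L^2_+$. Applying $\Pi$ therefore gives the Riccati equation
\begin{equation}\label{ric}
D\alpha+c\alpha+\alpha^2=-G,\qquad G:=ch_++2i\kappa\Pi\Re h+\alpha(h_++\overline{h_-})+h_+\overline{h_-}.
\end{equation}
Each term of $G$ lies in $L^2_+$, so its scalar products with $\alpha$ and with $\eta$ coincide.

\begin{lemma}\label{coer}
There is an absolute constant $\eps_0\in(0,1)$ with the following property. If $u\in E^1$, $\kappa\ge1$ and $\|F_\kappa[u]\|_2\le\eps_0$, then $\|n\|_\infty^2\le3\kappa$ and $c\|\eta\|_2\lesssim\kappa$.
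\end{lemma}

\begin{proof}
Assume that $\eps:=\|F\|_2\le1$, and let
\[
\Lambda=\kappa+\|n\|_\infty^2,\qquad\mathcal E=\int(c+|n|^2)|\alpha|^2 .
\]
Then $\|h\|_2\le\eps\Lambda^{1/2}$, $|\eta|\le c+|n|^2\le\Lambda$ and $|\eta|\le2|\alpha|$. Hence
\begin{equation}\label{Ebd}
\|\eta\|_3^3+c\|\eta\|_2^2\lesssim\mathcal E,\qquad\|\alpha\eta\|_2^2\le\Lambda\mathcal E .
\end{equation}

Take the real part of the scalar product of \eqref{ric} with $\alpha$. We have $\langle D\alpha,\alpha\rangle\ge0$ and $\Re(c+\alpha)=\frac12(c+|n|^2)$. Pairing the first two terms of $G$ with $\alpha$ and the others with $\eta$, we find
\[
\tfrac12\mathcal E\le3\kappa\int|F||n||\alpha|+2\|h\|_2\|\alpha\eta\|_2+\|h\|_2^2\|\eta\|_\infty\le5\eps\Lambda\mathcal E^{1/2}+\eps^2\Lambda^2 .
\]
Thus $\mathcal E\lesssim\eps^2\Lambda^2$. Since $\Pi$ is bounded on $L^3$, it follows that $\|\alpha\|_3\lesssim(\eps\Lambda)^{2/3}$.

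Let $J$ be any interval of length $1/\Lambda$. H\"older's inequality gives
\[
\|\eta\|_{L^2(J)}+\|g_+\|_{L^2(J)}+\|g_-\|_{L^2(J)}\lesssim\Lambda^{-1/6}\|\alpha\|_3+\|h\|_2\lesssim\eps^{2/3}\Lambda^{1/2}.
\]
By \eqref{etaeq},
\[
\sup_J|\eta|\le\Lambda\int_J|\eta|+\int_J|\eta'|\lesssim\eps^{2/3}\Lambda .
\]
Therefore $\Lambda\le2\kappa+C\eps^{2/3}\Lambda$, with an absolute constant $C$. For small $\eps$ this gives $\Lambda\le4\kappa$. The bound on $\eta$ then follows from \eqref{Ebd}.
\end{proof}

For $\Q\subset E^1$, let $\Q^*$ be the set of all values $u(t)$ of solutions with $u(0)\in\Q$, together with $\Q$ itself.

\begin{proposition}\label{equi}
If $\Q\subset E^1$ is equicontinuous, so is $\Q^*$. For every sufficiently large $\kappa$ we have, uniformly on $\Q^*$,
\begin{equation}\label{nbd}
\|F\|_2\le\eps_0,\qquad\|n\|_\infty+\|g\|_2+\|n'\|_Z\le C_\kappa .
\end{equation}
\end{proposition}

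\begin{proof}
For $u\in\Q$, put $\phi=P_Nu$ and $w=u-\phi$. Applying $L_u-i\kappa$ to both sides shows that
\begin{equation}\label{Fsplit}
F_\kappa[u]=w+R_u(i\kappa)\big(D\phi+u\Pi(|\phi|^2-c+\bar w\phi)+i\kappa w\big).
\end{equation}
By Lemma \ref{spaces} and \eqref{resbd}, $\|F_\kappa[u]\|_2\le2\|w\|_2+C_N\kappa^{-1/2}$ for $\kappa\ge\kappa_0$. Hence $\sup_\Q\|F_\kappa\|_2\to0$ as $\kappa\to\infty$. By Lemma \ref{cons}(b), the same is true on $\Q^*$.

For large $\kappa$, Lemma \ref{coer} now bounds $\|n\|_\infty$ on $\Q^*$. It also bounds $\|\eta\|_2$ if $c=1$. If $c=0$, we use instead $\|\eta\|_2\le\|n\|_\infty\|n\|_2$ and the conservation of $\|u\|_2$. So $g$ is bounded in $L^2$, and \eqref{neq} with $u=n+F$ bounds $n'$ in $Z$. This proves \eqref{nbd}.

Since $u'=n'+F'$ and
\begin{equation}\label{mod}
|u|^2-c=\eta+2\Re h+|F|^2 ,
\end{equation}
the set $\Q^*$ is bounded in $E^0$. Finally, $\|u-P_Nu\|_2\le\|F_\kappa[u]\|_2+C_\kappa N^{-1/2}$ on $\Q^*$. Choosing first $\kappa$ and then $N$ large, we obtain equicontinuity.
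\end{proof}

The Riccati equation also prevents any loss at spatial infinity.

\begin{lemma}\label{tight}
Let $c=1$ and fix $\kappa\ge1$. Suppose that $v_j\in E^1$ converges in $L^2_{\loc}$, that $F_j=F_\kappa[v_j]$ converges in $L^2$, and that $\|F_j\|_2\le\eps_0$. Then $v_j'$ and $|v_j|^2-1$ converge in $H^{-1}$.
\end{lemma}

\begin{proof}
By Lemma \ref{coer}, $n_j$ is bounded in $L^\infty$ and $\eta_j$ is bounded in $Y$. Both converge in $L^2_{\loc}$. Hence $h_j$ converges in $L^2$, while $\alpha_j$ is bounded in $L^2$ and converges in $L^2_{\loc}$. It follows that $G_j$ converges in $Z$.

By \eqref{ric}, the difference $\beta=\alpha_j-\alpha_k$ satisfies
\[
D\beta+(1+\alpha_j+\alpha_k)\beta=G_k-G_j .
\]
Since $\Re(1+\alpha_j+\alpha_k)=\frac12(|n_j|^2+|n_k|^2)$, we get
\[
\|\beta\|_{\dot H^{1/2}}^2+\frac12\int|n_j|^2|\beta|^2\le|\langle G_j-G_k,\eta_j-\eta_k\rangle|\longrightarrow0\quad\text{as }j,k\to\infty .
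\]
The set $\{|n_j|^2<\frac12\}$ has measure at most $4\|\eta_j\|_2^2\le C$. The integral of $|\beta|^2$ over it is therefore at most $C\|\beta\|_4^2\le C\|\beta\|_2\|\beta\|_{\dot H^{1/2}}$, which tends to zero. Thus $\beta\to0$ in $L^2$, so $\eta_j$ and $g_j$ converge in $L^2$. By \eqref{neq} and \eqref{mod}, $n_j'$ and $|v_j|^2-1$ converge in $Z\subset H^{-1}$.
\end{proof}

\subsection{Higher regularity}

\begin{proposition}\label{high}
Let $s\ge0$, and let $\Q\subset E^1$ be equicontinuous and bounded in $E^s$. Then $\Q^*$ is bounded in $E^s$. If moreover $\|u-P_Nu\|_{H^s}\to0$ uniformly on $\Q$ as $N\to\infty$, the same holds on $\Q^*$.
\end{proposition}

\begin{proof}
Fix $\kappa$ as in \eqref{nbd}. Call $r>0$ \emph{good} if, uniformly for $u\in\Q^*$,
\begin{itemize}
\item $\Dom\langle L_u\rangle^r=H^r$ with equivalent norms, where $\langle\lambda\rangle=(1+\lambda^2)^{1/2}$;
\item $n'$ is bounded in $H^{r-1}$.
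\end{itemize}
By interpolation, any exponent smaller than a good one is good. If $r$ is good, then \eqref{inter} shows that the propagators are uniformly bounded on $H^r$. If also $r\le s$, then $F=u-n$ is bounded in $H^r$ on $\Q$, hence on $\Q^*$ by Lemma \ref{cons}(b). In that case $\Q^*$ is bounded in $E^r$.

\emph{Step 1: every $r<\frac12$ is good.} The bound on $n'$ follows from \eqref{nbd}. For $K\in\{1,2,4,\dots\}$, let $\Delta_K$ and $\Gamma_K$ be the spectral projections of $L_u$ and of $D$ onto $\{K\le\langle\lambda\rangle<2K\}$. Apply \eqref{resbd} and its analogue for $\bar uR_0$, with $z=i\kappa_0K$. This gives $\|\bar u\Delta_K\|+\|\bar u\Gamma_K\|\lesssim K^{1/2}$. So $\Theta=\Delta_K\Gamma_N$ satisfies
\[
\|L_u\Theta-\Theta D\|=\|\Delta_KT_u\Gamma_N\|\lesssim(KN)^{1/2}.
\]
If $K\ge8N$ or $N\ge8K$, the left side is at least $\frac14\max(K,N)\|\Theta\|$. In all cases, therefore,
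\[
\|\Delta_K\Gamma_N\|\lesssim\min(K/N,N/K)^{1/2}.
\]
Schur's test gives the equivalence of norms for $r<\frac12$.

\emph{Step 2: if $\Q^*$ is bounded in $E^{1/4}$, then $1$ is good.} Now $u$ is bounded in $L^\infty+(L^2\cap L^4)$. Multiplication by $u$ or $\bar u$ therefore maps $Y$ to $L^2\cap L^4$, and maps $L^2\cap L^4$ to $L^2$. Hence $\|T_uf\|_2\lesssim\|f\|_Y$. With Lemma \ref{res}(b), this gives the equivalence of norms. Also, $g=\bar un-c$ is bounded in $L^2$ and in $L^4+L^\infty$, hence in $L^4$. By \eqref{neq}, $n'$ is bounded in $L^2$.

\emph{Step 3: if the integer $k\ge1$ is good and $\Q^*$ is bounded in $E^k$, then $k+1$ is good.} Here $T_u$ is uniformly bounded on $H^k$, which gives the equivalence of norms at order $k+1$. The functions $F$ and $g=|u|^2-c-\bar uF$ are bounded in $H^k$. By \eqref{neq}, so is $n'$.

These steps produce a good exponent $r>s$, and the first assertion follows. For the second, note that $\|n-P_Kn\|_{H^s}\lesssim K^{s-r}$ on $\Q^*$. So it suffices to consider $F$. The propagators are bounded on $H^s$ and on $H^r$, whence
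\[
\|(1-P_K)F[u(t)]\|_{H^s}\lesssim K^{s-r}N^r+\|(1-P_N)F[u(0)]\|_{H^s}.
\]
We choose first $N$ and then $K$ large.
\end{proof}

\section{Explicit formula for non-chiral solutions}

For $q\in L^2+L^\infty$, set
\[
W_\sigma(q)=e^{i\sigma L_q}e^{-i\sigma D},\qquad W_\pm(q)=\slim_{\sigma\to\pm\infty}W_\sigma(q),
\]
whenever the limit exists. Let $A_t^0=X+2tD=2tM_t^{-1}DM_t$. Then
\[
e^{i\sigma A_t}e^{-i\sigma A_t^0}=M_t^{-1}W_{2t\sigma}(M_tu_0)M_t,\qquad e^{i\sigma X}e^{it\partial_x^2}=e^{it\partial_x^2}e^{i\sigma A^0_t}.
\]
If a sequence of unitary operators converges strongly to a unitary operator, so do the adjoints. Hence \eqref{Uformula} holds with $U(t)$ unitary if and only if $W_\pm(M_tu_0)$ exists and is unitary, where $\pm$ is the sign of $t$. In that case,
\begin{equation}\label{UW}
U(t)=e^{it\partial_x^2}M_t^{-1}W_\pm(M_tu_0)^*M_t .
\end{equation}
With $q=M_tu_0$, $\zeta=z/2t$ and $\tilde p=2tM_tp$, the equation for $p$ in Theorem \ref{formula} becomes
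\begin{equation}\label{peq}
(D+T_q-\zeta)\tilde p=q .
\end{equation}
By Lemma \ref{res}, it has at most one solution in $Y$ when $|\Im\zeta|\ge\kappa_0$.

\subsection{Solutions in the energy space}

\begin{proposition}\label{enform}
Let $u\in C(I;E^1)$ be a solution with datum $u_0$, and let $t\in I\setminus\{0\}$. Then its propagator is given by \eqref{Uformula}, and $u(t)=(X-z)U(t)p$, with $z$ and $p$ as in Theorem \ref{formula}. In particular, $u$ is determined by $u_0$.
\end{proposition}

\begin{proof}
Let $\hat f\in C_c^\infty$, and put $g_\sigma(\tau)=e^{i\tau\partial_x^2}e^{-i\sigma A^0_t}f$. Then $|\hat g_\sigma(\tau,\xi)|=|\hat f(\xi+\sigma)|$. In particular, $\|g_\sigma\|_\infty\le C$ and $\|g_\sigma'\|_\infty\le C\sigma$ for $\sigma\ge1$. For large positive $\sigma$, the Fourier supports give
\[
(i\partial_\tau-\cH_u)g_\sigma=-2u\Pi D(\bar ug_\sigma)=-2u\Pi D(\bar wg_\sigma),\qquad w=(1-P_{\sigma/4})u(\tau).
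\]
The $L^2$ norm of this error is at most $C(\|w'\|_2+\sigma\|w\|_2)\le C\|w'\|_2$. This tends to zero as $\sigma\to+\infty$, uniformly for $\tau$ between $0$ and $t$. By \eqref{duh},
\[
U(t)^*e^{it\partial_x^2}e^{-i\sigma A^0_t}f-e^{-i\sigma A^0_t}f\longrightarrow0 .
\]
By Lemma \ref{cons}(c), $e^{i\sigma A_t}=U(t)^*e^{i\sigma X}U(t)$. Applying this operator, we get
\[
e^{i\sigma A_t}e^{-i\sigma A^0_t}f\longrightarrow U(t)^*e^{it\partial_x^2}f .
\]
By density, this proves \eqref{UW} and \eqref{Uformula}.

Next, the functions $p_\eps=U(t)^*(X-z)^{-1}(\chi_\eps u(t))$ converge in $L^2$ to $p:=U(t)^*(X-z)^{-1}u(t)$. By Lemma \ref{cons}(a) and (c),
\[
(A_t-z)p_\eps=U(t)^*(\chi_\eps u(t))\longrightarrow u_0
\]
in distributions. So $\tilde p\in L^2$ solves \eqref{peq}. Then $\tilde p'\in L^2+L^\infty$, and hence $\tilde p\in Y$.
\end{proof}

We now quote the local existence result. It is contained in \cite[Corollary 1.2]{ABIK}, where $t$ is replaced by $-t$. Both time directions follow from the symmetry $u(t,x)\mapsto\overline{u(-t,-x)}$. See also \cite[Section 3]{Ch} for data in $E$, and \cite{MP} for data in $H^2$.

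\begin{theorem}[\cite{ABIK}]\label{local}
Let $u_0\in L^\infty$ with $u_0'\in H^1$. There is $T>0$, depending only on an upper bound for $\|u_0\|_\infty+\|u_0'\|_{H^1}$, such that \eqref{eq} has a solution $u\in C([-T,T];L^\infty)$ with $u'\in C([-T,T];H^1)$ and $u(0)=u_0$.
\end{theorem}

For such a solution $\partial_tu\in C([-T,T];L^2)$, so $u-u_0\in C([-T,T];H^2)$. If $u_0\in E^\infty$, we therefore have $u\in C([-T,T];E^2)$, and Proposition \ref{high} bounds $u$ in every $E^k$, independently of $T$. Thus the solution is global, and it is unique by Proposition \ref{enform}. This defines a group $S(t)$ on $E^\infty$, which commutes with translations.

\subsection{A uniform estimate for the wave operator}

The next lemma is a quantitative form of Cook's method \cite[Section XI.3]{RS}. Its constants do not involve any regularity of the part $w$ of the datum. Put $\omega_\sigma(x)=(x-\sigma+i)^{-1}$.

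\begin{lemma}\label{cook}
Let $\Q\subset E^\infty$ be admissible, let $J\subset(0,\infty)$ be compact, and let $f\in C_c^\infty$. Suppose that $u=\phi+w\in\Q$, with $\|\phi\|_{W^{1,\infty}}\le m$ and $\|w\|_2\le1$. Put $b(\sigma)=\|\omega_\sigma w\|_2$. Then, for $t\in J$, $q=M_tu$ and $\tau\ge1$,
\[
\|W_+(q)f-W_\tau(q)f\|_2^2\le C\int_\tau^\infty b(\sigma)^2\,d\sigma+\frac{C_m}{\tau}.
\]
Here $C$ depends only on $\Q$ and $f$, while $C_m$ depends also on $m$ and $J$. For $J\subset(-\infty,0)$, the analogous estimate holds for $W_-(q)f-W_{-\tau}(q)f$, with $b(-\sigma)$ in place of $b(\sigma)$.
\end{lemma}

\begin{proof}
We treat $t>0$. The other case is identical, since what matters is that $\sigma/t>0$. Write $M=M_t$, $\omega=\omega_\sigma$ and $b=b(\sigma)\le1$, where $\sigma\ge1$.

\emph{Step 1.} Let $k\in H^1$ satisfy $Dk=k_1+qk_2$, with $\|k\|_Y+\|k_1\|_2+\|k_2\|_2\le C$. We claim that
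\begin{equation}\label{claim}
\|\Pi(\omega\bar qk)\|_2+\Big|\int\omega\bar qk\Big|\le Cb+\frac{C_m}\sigma .
\end{equation}
The contribution of $w$ is at most $b(\|k\|_\infty+\|k\|_2)$. It remains to consider $G=\bar M\omega\bar\phi k$. We compute
\[
\Big(D+\frac\sigma{2t}\Big)G=\Big[-\frac{x-\sigma}{2t}G+\bar MkD(\omega\bar\phi)+\omega\bar\phi(\bar Mk_1+\phi k_2)\Big]+\omega w\bar\phi k_2 .
\]
The bracket has $L^2$ norm at most $C_m$, and the last term has $L^1$ norm at most $C_mb$. Dividing by $\xi+\sigma/2t$ on $\{\xi\ge0\}$, we obtain
\[
\|\Pi G\|_2\le C_m(\sigma^{-1}+\sigma^{-1/2}b)\le b+C_m\sigma^{-1}.
\]
For the integral, put $\ell=\omega\bar\phi k/(x+i)$. Since $x\bar M=-2tD\bar M$,
\[
\int G=i\int\bar M\ell+2t\int\bar MD\ell .
\]
The function $\omega/(x+i)=\sigma^{-1}\big(\omega-(x+i)^{-1}\big)$ and its derivative are $O(\sigma^{-1})$ in $Y$. Also, $\bar\phi k$ and its derivative are bounded by $C_m$ in $Z$. Hence $|\int G|\le C_m/\sigma$, and \eqref{claim} follows.

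The commutator $[\omega,\Pi]$ has kernel $-\frac{i}{2\pi}\omega(x)\omega(y)$. So \eqref{claim} also gives
\begin{equation}\label{claim2}
\|\omega\Pi(\bar qk)\|_2\le Cb+\frac{C_m}\sigma .
\end{equation}

\emph{Step 2.} The operator $W_+=W_+(q)$ exists by Proposition \ref{enform}, and it intertwines $D$ and $L_q$. Put $f_\sigma=f(\cdot-\sigma)$ and $y_\sigma=e^{-i\sigma L_q}W_+f$. Then $\|y_\sigma\|_2+\|L_qy_\sigma\|_2\le2\|f\|_{H^1}$. By Lemma \ref{res}(b), $k=y_\sigma$ satisfies the hypothesis of Step 1. So does $k=|\omega|^{-2}f_\sigma$, which is a translate of $(1+x^2)f$.

Since $\|W_\tau f\|_2=\|W_+f\|_2$ and $\partial_\sigma W_\sigma f=ie^{i\sigma L_q}T_qf_\sigma$, we have
\[
\|W_+f-W_\tau f\|_2^2=2\Re\langle W_+f-W_\tau f,W_+f\rangle\le2\int_\tau^\infty|\langle\bar qf_\sigma,\Pi(\bar qy_\sigma)\rangle|\,d\sigma .
\]
Multiplication by $\omega$ preserves $L^2_+$. Hence
\[
\langle\bar qf_\sigma,\Pi(\bar qy_\sigma)\rangle=\big\langle\Pi(\omega\bar q|\omega|^{-2}f_\sigma),\ \omega\Pi(\bar qy_\sigma)\big\rangle .
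\]
By \eqref{claim} and \eqref{claim2}, this has modulus at most $(Cb+C_m/\sigma)^2$. Integrating in $\sigma$ completes the proof.
\end{proof}

\subsection{Rough data}

\begin{proposition}\label{weak}
Let $u_j\in E^\infty$ be an equicontinuous sequence that converges to $u$ in $L^2_{\loc}$, and let $t_j\to t\ne0$. Let $U_j$ be the propagator of $S(\cdot)u_j$ at time $t_j$. Then the unitary operator $U$ and the function $p$ of Theorem \ref{formula} exist for the datum $u$ and the time $t$. Moreover,
\[
U_j\to U\ \text{ strongly},\qquad S(t_j)u_j\to(X-z)Up\ \text{ in }L^2_{\loc}.
\]
\end{proposition}

\begin{proof}
The functions $q_j=M_{t_j}u_j$ and $q=M_tu$ form an admissible set, and $q_j\to q$ in $L^2_{\loc}$. Let $\pm$ be the sign of $t$.

\emph{Step 1: convergence of $U_j^*$.} Apply Lemma \ref{cook} with $\phi=P_Nu_j$, and note that $\int_\R b^2=\pi\|u_j-P_Nu_j\|_2^2$. Choosing first $N$ and then $|\sigma|$ large, we see that $W_\sigma(q_j)f\to W_\pm(q_j)f$ uniformly in $j$, for every $f\in C_c^\infty$. For fixed $\sigma$, Lemma \ref{res}(c) gives $W_\sigma(q_j)f\to W_\sigma(q)f$. Hence $W_\pm(q)$ exists and is the strong limit of $W_\pm(q_j)$. Define $U$ by \eqref{UW}. Then $U_j^*\to U^*$ strongly.

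\emph{Step 2: unitarity.} By Proposition \ref{equi}, the sequence $v_j=S(t_j)u_j$ is equicontinuous. So every subsequence has a further subsequence that converges in $L^2_{\loc}$. The propagator of $S(\cdot)v_j$ at time $-t_j$ is $U_j^*$. Step 1, applied to $v_j$ and $-t_j$, shows that $U_j$ converges strongly along that subsequence. The limit must be $U$. Thus $U_j\to U$ strongly. Both $U$ and $U^*$ are isometries, so $U$ is unitary and \eqref{Uformula} holds.

\emph{Step 3: convergence of $p_j$.} Fix $\zeta$ with $|\Im\zeta|\ge\kappa_0$. Put $\phi=P_Nu$, $w=u-\phi$ and $k=\phi/(\frac{x}{2t}-\zeta)$. Then $(D-\zeta)(M_tk)=M_t\phi+M_tDk$. Hence \eqref{peq} has the solution
\[
\tilde p=M_tk-R_q(\zeta)\big(M_tDk+T_q(M_tk)\big)+R_q(\zeta)(M_tw)\in Y .
\]
The same formula holds for $u_j$ and $t_j$. For fixed $N$, the functions $P_Nu_j$ and their derivatives converge boundedly and locally uniformly. So $M_{t_j}k_j\to M_tk$ in $Y$ and $M_{t_j}Dk_j\to M_tDk$ in $L^2$. By Lemma \ref{res}(c), the first two terms in the formula for $\tilde p_j$ converge. The last term is uniformly small when $N$ is large. Therefore $p_j\to p$ in $L^2$. By Proposition \ref{enform},
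\[
(X-2t_j\zeta)^{-1}v_j=U_jp_j\longrightarrow Up\quad\text{in }L^2 .\qedhere
\]
\end{proof}

\section{Global well-posedness}

\subsection{Construction of the flow}

\begin{proof}[Proof of Theorems \ref{main} and \ref{formula}]
Let $u_j\in E^\infty$ converge in $E^s$ to $u$, and let $t_j\to t$. We show that $v_j=S(t_j)u_j$ converges in $E^s$. Since $E^\infty$ is dense in $E^s$, this gives the existence and uniqueness of the continuous extension.

\emph{Step 1: $s=0$ and $t\neq0$.} The sequence $u_j$ is equicontinuous, so Proposition \ref{weak} applies. If $c=0$, then $v_j=U_ju_j\to Uu$ in $L^2$, as required.

Let $c=1$. Then $v_j$ converges in $L^2_{\loc}$. Fix a large $\kappa$. By \eqref{Fsplit} with $N=1$, Lemma \ref{spaces}(a) and Lemma \ref{res}(c), $F_\kappa[u_j]$ converges in $L^2$. Hence $F_\kappa[v_j]=U_jF_\kappa[u_j]$ converges in $L^2$, and its norm is at most $\eps_0$ by \eqref{nbd}. By Lemma \ref{tight}, $v_j'$ and $|v_j|^2-1$ converge in $H^{-1}$.

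It remains to show that $v_j$ is a Cauchy sequence in $L^2_{\ul}$. If it is not, there are $\delta>0$, indices $j_m,k_m\to\infty$ and points $x_m$ such that
\[
\|v_{j_m}-v_{k_m}\|_{L^2(x_m,x_m+1)}\ge\delta .
\]
The translates $u_{j_m}(\cdot+x_m)$ and $u_{k_m}(\cdot+x_m)$ form an equicontinuous set, and their difference tends to zero in $L^2_{\ul}$. Along a subsequence, they converge in $L^2_{\loc}$ to a common limit. By Proposition \ref{weak} and translation invariance, $v_{j_m}(\cdot+x_m)$ and $v_{k_m}(\cdot+x_m)$ then have a common limit in $L^2_{\loc}$. This is a contradiction.

\emph{Step 2: $s=0$ and $t=0$.} Write $v_j=S(t_j-1)S(1)u_j$, and apply Step 1 twice.

\emph{Step 3: $s>0$.} We already know that $v_j$ converges in $E^0$. By Proposition \ref{high}, $\|v_j-P_Nv_j\|_{H^s}\to0$ uniformly in $j$. Hence $v_j'$ converges in $H^{s-1}$, and Lemma \ref{spaces}(b) gives convergence in $E^s$.

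Property (i) follows from density and joint continuity. For (ii), apply Proposition \ref{high} to the set of all $P_Nu_0$, where $N\ge1$ and $u_0$ ranges over the given set of data, and pass to the limit. If $s>\frac12$, the map $u\mapsto u\Pi D(|u|^2)$ is continuous from $E^s$ to $H^{s-1}$, so \eqref{eq} passes to the limit. The uniqueness in (iii) is Proposition \ref{enform}.

Finally, Theorem \ref{formula} follows from Proposition \ref{weak} with $u_j=P_ju_0$, together with Step 1 when $c=0$.
\end{proof}

\subsection{Scattering on the zero background}

\begin{proof}[Proof of Corollary \ref{scat}]
Every $q\in L^2$ can be written as $M_{\pm1}u_0$ with $u_0\in L^2$. So $W_\pm(q)$ exists, and we may define $\mathcal N_\pm(q)=W_\pm(q)^*q$. By Theorem \ref{formula} and \eqref{UW},
\[
e^{-it\partial_x^2}S(t)u_0=M_t^{-1}\mathcal N_\pm(M_tu_0),\qquad\pm t>0 .
\]
Taking $t=\pm1$ and using Theorem \ref{main}, we see that $\mathcal N_\pm$ is a homeomorphism of $L^2$. Since $M_t^{\pm1}\to1$ strongly as $|t|\to\infty$, the right side converges to $\mathcal N_\pm(u_0)$.
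\end{proof}

\subsection{Discontinuity below the critical regularity}

\begin{proof}[Proof of Theorem \ref{sharp}]
Put $w_j=e^{-ijx}\psi$, $q=M_tu_0$, $q_j=q+M_tw_j$ and $q_*=e^{i\theta}q$. These potentials are uniformly bounded. Since $\theta'=|\psi|^2$,
\[
\tilde L:=L_q+|\psi|^2=e^{-i\theta}L_{q_*}e^{i\theta}.
\]
For every $f\in L^2$, we have $\Pi(e^{ijx}f)-e^{ijx}f\to0$ in $L^2$ and $e^{\pm ijx}f\to0$ in $H^{-1}$. It follows that
\begin{equation}\label{osc}
(L_{q_j}-\tilde L)f=M_tw_j\Pi(\bar qf)+u_0\bar w_jf+o_{L^2}(1)\longrightarrow0\quad\text{in }H^{-1}.
\end{equation}
The resolvents $R_{q_j}(\zeta)$ are uniformly bounded from $H^{-1}$ to $L^2$. So $L_{q_j}\to\tilde L$ in the strong resolvent sense.

Let $f\in C_c^\infty$. For large $\sigma$, $\theta$ vanishes on the support of $f(\cdot-\sigma)$. For such $\sigma$ we obtain $W_\sigma(q_j)f\to e^{-i\theta}W_\sigma(q_*)f$. Lemma \ref{cook} applies with $\phi=u_0$ and $w=w_j$, and $b$ does not depend on $j$. Hence $W_+(q_j)\to e^{-i\theta}W_+(q_*)$ strongly. The limit is unitary, so \eqref{UW} gives $U_j\to U_*e^{i\theta}$ strongly. Here $U_j$ and $U_*$ are the propagators at time $t$ for the data $u_0+w_j$ and $e^{i\theta}u_0$.

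Let $\tilde p_j$ and $\tilde p_*$ be the corresponding solutions of \eqref{peq}. Then $(\tilde L-\zeta)(e^{-i\theta}\tilde p_*)=q$. By \eqref{osc},
\[
(L_{q_j}-\zeta)(\tilde p_j-e^{-i\theta}\tilde p_*)=M_tw_j-(L_{q_j}-\tilde L)(e^{-i\theta}\tilde p_*)\longrightarrow0\quad\text{in }H^{-1}.
\]
Thus $p_j\to e^{-i\theta}p_*$ in $L^2$, and $U_jp_j\to U_*p_*$ in $L^2$. The stated convergence now follows from \eqref{uformula}.

Finally, $w_j\to0$ in $H^s$ for $s<0$. Suppose that $\psi\neq0$ is supported to the right of a point where $u_0$ does not vanish. Then $e^{i\theta}u_0\neq u_0$, and hence $S(t)(e^{i\theta}u_0)\neq S(t)u_0$.
\end{proof}

\end{document}
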